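# Euler products of rational functions and meromorphic continuation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Anyone who calculates zeta functions of groups and rings soon builds up a stock of Euler products

$$\prod_p W(p,p^{-s}) \tag{1.1}$$

in which one rational function $W(X,Y)$ supplies almost all the local factors. Many are recorded in the book [10] of du Sautoy and Woodward. A few extend meromorphically to the whole plane for a visible reason. For example, the subgroups of the discrete Heisenberg group are counted by

$$W(X,Y)=\frac{1-X^3Y^3}{(1-Y)(1-XY)(1-X^2Y^2)(1-X^3Y^2)},$$

and each binomial contributes a translate of the Riemann zeta function.

Estermann [11] proved in 1928 that when $W$ is an integer polynomial in $Y$ alone, there is no other way for (1.1) to extend to the plane. The same has been conjectured for polynomials in two variables. This is Conjecture 1.11 of [10], often attributed to Rudnick and du Sautoy. In this paper we prove it, for rational functions as well as polynomials and over any number field.

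*Definition* 1.1. (1) Let $\mathbb A$ be the ring of quotients $g(X)/h(X)$ with $g,h\in\mathbb Z[X]$ and $h$ monic. Call $W$ *admissible* if $W=P/Q$ with $P,Q\in 1+Y\mathbb A[Y]$.

(2) Call $W$ *cyclotomic* if it is a finite product of factors $(1-X^aY^b)^{\pm1}$ with $a,b\in\mathbb Z$ and $b\ge1$.

(3) For a number field $K$ and an admissible $W$, put

$$Z_W(s)=\prod_{\mathfrak p}W(N\mathfrak p,N\mathfrak p^{-s}).$$

The product is over the primes of $K$ at which the coefficients are defined, and it converges for $\Re(s)$ large.

THEOREM 1.2. *Let $W$ be admissible. Then $Z_W(s)$ extends meromorphically to $\mathbb C$ if and only if $W$ is cyclotomic.*

We also determine where the continuation stops. Write

$$W(X,Y)=\prod_i(1-\omega_iY)^{m_i},$$

where the *roots* $\omega_i$ are distinct nonzero Puiseux series at $X=\infty$ and the $m_i$ are nonzero integers. The exponent of the leading term of $\omega_i$ is its *slope*. A root is *trivial* if it is a root of unity times a rational power of $X$.

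If $W$ is not cyclotomic then it has a nontrivial root (Lemma 2.1), and we let $\beta(W)\in\mathbb Q$ be the largest slope of such a root. For a polynomial with no cyclotomic factor, $\beta(W)$ is the larg value of $n/m$ among its monomials $X^nY^m$ with $m\geq1$.

THEOREM 1.3. *Let $W$ be admissible and not cyclotomic, and put $\beta=\beta(W)$. Then $Z_W(s)$ extends meromorphically to $\Re(s)>\beta$. Neither $Z_W(s)$ nor its logarithmic derivative extends meromorphically to a neighbourhood of $s=\beta$.*

The continuation to $\Re(s)>\beta$ is standard; the content of the theorem is its last sentence.

Earlier results in this direction follow Estermann in finding zeros or poles that accumulate on the boundary. Dahlquist [5] and Kurokawa [14] widened the class of one-variable factors that can be treated in this way. In two variables the terms of $W$ of largest slope form the *ghost* of du Sautoy and Grunewald [8]. Du Sautoy and Woodward [10, Ch. 5] proved that $\Re(s)=\beta$ is a natural boundary for a polynomial whose ghost is not cyclotomic. They also treated a range of polynomials with cyclotomic ghost, some under the Riemann hypothesis. Analogues in several complex variables are due to Bhowmik, Essouabri and Lichtin [1] and to Delabarre [6]. For recent work on particular Euler products see Blomer and Voll [4].

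Bhowmik and Schlage-Puchta [2], [3] analysed the reach of this method and isolated a class of functions $W$ for which no zeros or poles accumulate at all. Consider for instance

$$\prod_p\left(1+(2-p^{-1})p^{-s}+p^{-2s}\right)=\frac{\zeta(s)^2}{\zeta(2s)^2}\prod_p\left(1-\frac{p^{-1-s}}{(1+p^{-s})^2}\right).$$

The last product converges and has no zeros in $\Re(s)>0$. Theorem 1.3 says that it is nevertheless singular at $s=0$. To our knowledge the conjecture had remained open.

Our argument resembles the method by which du Sautoy and Grunewald [7, §4] continued Euler products of cone integrals. They separate from the local factors the finitely many terms that obstruct convergence, sum these over the primes by means of $L$-functions, and locate the surviving pole by an extremal argument. We take similar steps with integral transforms of $Z_W'/Z_W$ taken at the point $\beta$.

If $Z_W$ were meromorphic at $\beta$, then the Mellin transform of $Z_W'/Z_W$ along a ray from $\beta$ would be meromorphic, and its residues would grow at most exponentially. When the ghost is cyclotomic we show that one of these two properties fails. The obstruction comes from the poles of $\sum_p p^{-z}\log p$ at the points $z=1/m$, which go back at least to Landau and Walfisz [15]. We also use the Mellin analysis of sums $\sum_k c(k)h(ks)$, as in Zagier [17], and Hadamard's integral for a termwise product of power series [12]. No hypothesis on the zeros of zeta functions is needed.

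The explicit formula for cone integrals in [7] lets us return to groups.

THEOREM 1.4. *Let $Z_{\mathcal D}(s)$ be an Euler product of cone integrals over $\mathbb Q$. Suppose that there is $W_0\in\mathbb Q(X,Y)$ with $Z_{\mathcal D}(s,p)=W_0(p,p^{-s})$ for almost all $p$. Then $Z_{\mathcal D}(s)$ extends meromorphically to $\mathbb C$ if and only if $W_0(X,Y)/W_0(X,0)$ is cyclotomic.*

THEOREM 1.5. *Let $G$ be a finitely generated nilpotent group, and let $\zeta_G^*(s)$ count its subgroups, or its normal subgroups, of finite index. Suppose that almost all local factors of $\zeta^*_G(s)$ are given by one rational function of $p$ and $p^{-s}$. Then $\zeta_G^*(s)$ extends meromorphically to $\mathbb C$ if and only if, up to finitely many Euler factors, it is a finite product of functions $\zeta(bs-a)^{\pm1}$.*

Two comments on the scope of these results are in order.

(1) If $h\in\mathbb Z[X^{-1},Y]$ has constant term 1, then $h(X,Y)/h(X,0)$ is admissible. So Euler products of polynomials in $p^{-1}$ and $p^{-s}$ are covered once each local factor is normalized to have constant coefficient 1.

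(2) It is expected that *every* point of the line $\Re(s)=\beta$ is singular. We do not prove this stronger statement.

## Notation

The number field $K$ is fixed, and $\zeta_K$ is its Dedekind zeta function.

In a sum or product over $\mathfrak p$ we write $N$ for $N\mathfrak p$.

A function on $\Re(s)>0$ is *meromorphic at* $0$ if it agrees near $0$ with a function meromorphic on a disc about $0$.

Implied constants may depend on $W$, on $K$ and on parameters already fixed.

## 2. A first continuation of the Euler product

LEMMA 2.1. *Every admissible function is the product of a cyclotomic function and an admissible function with no trivial root.*

*Proof.* The ring $\mathbb A$ is a localization of $\mathbb Z[X]$, so it is a unique factorization domain. By Gauss's lemma, a factor of $P$ or $Q$ over $\mathbb Q(X)$ with constant term 1 lies in $\mathbb A[Y]$.

Let $\omega$ be a trivial root of slope $a/b$, in lowest terms. Then $1-\omega Y$ divides $1-(X^aY^b)^n$ for some $n$. The irreducible factors of this binomial over $\mathbb Q(X)$ are cyclotomic polynomials in $X^aY^b$. They have only trivial roots and are cyclotomic in our sense. Remove all such factors from $P$ and $Q$. $\square$

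The Euler product of $1-X^aY^b$ is $\zeta_K(bs-a)^{-1}$. Hence Theorem 1.2 follows from Theorem 1.3, and in proving the latter we may assume that $W\neq1$ has no trivial root.

Choose $q\geq1$ such that all roots are convergent Laurent series in $\varepsilon=X^{-1/q}$. Multiply the roots by $X^{-\beta}$, keeping their names, and put

$$V(\varepsilon,T)=W(X,X^{-\beta}T)=\prod_i\bigl(1-\omega_i(\varepsilon)T\bigr)^{m_i}.$$

The $\omega_i(\varepsilon)$ are now holomorphic at $0$, and none is a constant root of unity. With $\varepsilon_N=N^{-1/q}$, we must study

$$f(s)=\prod_{\mathfrak p}V(\varepsilon_N,N^{-s})$$

at $s=0$. A single local factor is a nonzero rational function of $N^{-s}$ and does not affect the question. We therefore restrict all sums and products to $N>N_0$, and enlarge $N_0$ when convenient. In particular the numbers $\omega_i(\varepsilon_N)$ are defined and distinct.

The numerator and denominator of $V$ have coefficients in $\mathbb Z[[\varepsilon]]$ and constant term 1. So the nonzero numbers $\omega_i(0)$, which we call the *ghost roots*, form a nonempty Galois-stable set of algebraic integers. By Kronecker's theorem exactly one of the following holds.

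(A) Some ghost root has modulus greater than 1.

(B) The ghost roots are roots of unity, and none is 1.

(C) The ghost roots are roots of unity, and one of them is 1.

LEMMA 2.2. *The function $f$ extends meromorphically to $\Re(s)>0$. Its divisor there is the sum of the divisors of the local factors and a divisor supported on*

$$\mathcal Z=\{(\rho-j/q)/k:\ \rho\text{ a zero or pole of }\zeta_K,\ 0\le j\le q,\ k\ge1\}.$$

*Proof.* Expand $V$ formally as $\prod_{j\ge0,k\ge1}(1-\varepsilon^jT^k)^{c_{j,k}}$ with integer exponents. Given $\sigma>0$, divide $V$ by the factors with $j\le q$ and $k\le1/\sigma$, and call the quotient $V_\sigma$. Every monomial $\varepsilon^jT^k$ in the Taylor series of $V_\sigma-1$ has $j>q$ or $k>1/\sigma$. So there is $\eta>0$ with

$$V_\sigma(\varepsilon_N,N^{-s})=1+O(N^{-1-\eta})$$

for $\Re(s)\ge\sigma$ and $N$ large. The Euler product of $V_\sigma$ therefore converges in this half-plane.

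The factors removed contribute integer powers of the functions $\zeta_K(ks+j/q)$. Their local factors have no zeros or poles in $\Re(s)>0$. $\square$

Sums over primes will be expressed through the function

$$H(z)=\sum_{\mathfrak p}N^{-z}\log N .$$

LEMMA 2.3. *The function $H$ extends meromorphically to $\Re(z)>0$. Its poles are simple and do not depend on $N_0$. Moreover:*

(1) *$H$ has a pole at $1/m$ for all large primes $m$;*

(2) *if $r>1$ is real, then $H$ is regular at $r/m$ for all large primes $m$.*

*Proof.* By Möbius inversion, $H(z)$ differs by an entire function from

$$-\sum_{n\geq1}\mu(n)\,\frac{\zeta_K'}{\zeta_K}(nz),$$

which converges locally uniformly for $\Re(z)>0$.

Let $r\ge1$. The $n$th term can have a pole at $r/m$ only if $n=m\rho/r$, where $\rho$ is one of the finitely many zeros or poles of $\zeta_K$ in $(0,1]$. Now $0<\rho/r\le1$, so $m\rho/r$ is an integer for arbitrarily large primes $m$ only if $\rho=r=1$. In that case $n=m$, and the residue is $-1/m$. $\square$

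Finally we record two facts about Mellin transforms. Let $\ell=e^{i\varphi}\mathbb R_{>0}$ be a ray, and write

$$\widehat g(y)=\int_\ell g(u)u^{y-1}\,du .$$

LEMMA 2.4. (1) *Suppose that $g$ is holomorphic near $\ell$, decays exponentially along $\ell$, and is meromorphic at $0$ with Laurent coefficients $g_n$. Then $\widehat g$ extends meromorphically to $\mathbb C$. Its only possible poles are simple poles at the integers $y=-n$, with residue $g_n$.*

(2) *Let $b\in\ell$, $a\notin\ell$ and $0<|a|<|b|$. For $\Re(y)>0$ and $y\notin\mathbb Z$,*

$$\int_0^b\frac{u^{y-1}}{u-a}\,du=\frac{\pi}{\sin\pi y}(-a)^{y-1}+\sum_{n\ge0}\frac{a^nb^{\,y-1-n}}{y-1-n},\tag{2.1}$$

*where $|\arg(-a)-\varphi|<\pi$.*

*Proof.* For small $b\in\ell$ we have

$$\int_0^b g(u)u^{y-1}du=\sum_n\frac{g_nb^{\,y+n}}{y+n},\tag{2.2}$$

and the integral over the rest of $\ell$ is entire. This proves (1).

For (2) take $0<\Re(y)<1$. The first term on the right of (2.1) is the integral over all of $\ell$. Subtract the integral from $b$ to $\infty$, expanded in powers of $a/u$, and continue analytically in $y$. $\square$

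## 3. Ghost roots outside the unit circle

For polynomials, case (A) is covered by [10, Ch. 5]. For rational functions we must also exclude the cancellation of zeros of one local factor by poles of another. We use Jarník's theorem [13]: a strictly convex or concave graph in a square of side $M$ contains $O(M^{2/3})$ lattice points.

PROPOSITION 3.1. *In case* (A) *the set of zeros and poles of $f$ accumulates at $0$.*

*Proof.* The equations $e^u=\omega_i(0)$ have solutions with $\Re(u)>0$, and only finitely many of these lie on any one ray from the origin. Choose such a solution $u_0$, of largest modulus on its ray. Number the roots so that $\omega_1,\dots,\omega_l$ are those with $\omega_i(0)=e^{u_0}$. Let $u_i(\varepsilon)$ be the logarithm of $\omega_i(\varepsilon)$ with $u_i(0)=u_0$, and put

$$\lambda_i(t)=\frac{u_0\log t}{u_i(t^{-1/q})}\qquad(1\le i\le l).$$

For $|t|$ large and $|\arg t|<2$ these functions are holomorphic, and for some $\eta>0$

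$$\lambda_i(t)=\log t+O(|t|^{-\eta}),\qquad t\lambda_i'(t)=1+O(|t|^{-\eta}).\tag{3.1}$$

In particular each is injective on the large positive reals.

The point $s_N=u_0/\lambda_1(N)$ is a zero or pole of the local factors of norm $N$. The points $s_N$ are distinct and tend to $0$, and $\arg s_N\to\arg u_0$. By Lemma 2.2, $s_N$ is a zero or pole of $f$ unless it lies in $\mathcal Z$ or is a zero or pole of a local factor of some norm $N'\ne N$.

There are $\gg M/\log M$ distinct norms $N$ in $[M,2M]$. It suffices to show that only $O(M^{1-\eta'})$ of them are exceptional, for some $\eta'>0$.

Suppose first that $s_N=(\rho-j/q)/k$. Then $\rho-j/q$ lies in a narrow sector about the ray of $u_0$ and has real part at most 1. This leaves finitely many $\rho$, and $k=O(\log M)$. So there are $O(\log M)$ such $N$.

Suppose next that $s_N=u/\log N'$ with $e^u=\omega_j(\varepsilon_{N'})$. Then $u$ lies in the same sector and has bounded real part, so it is bounded. Each $N'$ therefore accounts for $O(1)$ values of $N$, and we may assume that $N'>M^{1/2}$. Now $u=u'+o(1)$, where $e^{u'}=\omega_j(0)$ and $u'$ lies on the ray of $u_0$. Also

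$$\log N'=\bigl(|u'|/|u_0|+o(1)\bigr)\log N .$$

If $u'\ne u_0$ then $|u'|<|u_0|$, so $N'\le M^{1-\eta'}$, and these cases are few enough.

We are left with $u'=u_0$, that is, with $\lambda_j(N')=\lambda_1(N)$ for some $j\le l$. By injectivity $j\ne1$. Since $u_j\neq u_1$, there are $a\ne0$ and $\kappa>0$ such that

$$\lambda_1(t)-\lambda_j(t)=a\,t^{-\kappa}\log t\,\bigl(1+O(|t|^{-\eta})\bigr).$$

By (3.1), for $|t|$ large and $|\arg t|<1$ the equation $\lambda_j(g)=\lambda_1(t)$ has a unique solution $g=g(t)$ with $g/t$ close to 1. It is holomorphic in $t$ and, after decreasing $\eta$,

$$g(t)=t+a\,t^{1-\kappa}\log t\,\bigl(1+O(|t|^{-\eta})\bigr).$$

Our pair of norms satisfies $N'=g(N)$. If $a$ is not real, this is impossible for large $N$. If $a$ is real, Cauchy's estimate gives, for real $t$,

$$g''(t)=a\,t^{-1-\kappa}\bigl(\kappa(\kappa-1)\log t+1-2\kappa+o(1)\bigr).$$

So $\Re\,g''$ has a fixed nonzero sign for large $t$, also when $\kappa=1$. By Jarník's theorem there are $O(M^{2/3})$ pairs $(N,N')$. $\square$

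## 4. An explicit formula for the Mellin transform

From now on we are in case (B) or (C). Put

$$\psi(\varepsilon,u)=\sum_i\frac{m_i\,\omega_i(\varepsilon)e^{-u}}{1-\omega_i(\varepsilon)e^{-u}}=\sum_{j\ge0}\varepsilon^j\psi_j(u),$$

so that $f'(s)/f(s)=\sum_{\mathfrak p}\psi(\varepsilon_N,s\log N)\log N$.

Each $\psi_j$ is a rational function of $e^{-u}$ that vanishes at $e^{-u}=0$. Its poles lie among the points where $e^u$ is a ghost root, and so on the imaginary axis. Thus

$$\psi_j(u)=\sum_{k\ge1}c_j(k)e^{-ku}\qquad(\Re(u)>0),$$

where $c_j(k)$ grows at most polynomially in $k$.

The function $V(0,T)$ is cyclotomic, so the contribution of $\psi_0$ to $f'/f$ is meromorphic on $\mathbb C$. Let $F(s)$ be $f'(s)/f(s)$ minus this contribution. We must show that $F$ is not meromorphic at $0$.

Let $I$ be the set of $i$ with $\omega_i(0)=1$; it is empty in case (B). For $i\in I$ let $u_i(\varepsilon)$ now denote the logarithm of $\omega_i(\varepsilon)$ that vanishes at $0$. These functions are distinct and not identically zero. Fix $\tau>0$ so small that

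$$\psi(\varepsilon,u)-\sum_{i\in I}\frac{m_i}{u-u_i(\varepsilon)}\tag{4.1}$$

is holomorphic for $|u|\le2\tau$ and small $|\varepsilon|$.

Fix an integer $J\ge2q$ and put

$$\delta_j=j/q,\qquad h_j(u)=H(\delta_j+u),\qquad r(\varepsilon,u)=\psi(\varepsilon,u)-\sum_{j<J}\varepsilon^j\psi_j(u).$$

Then

$$F(s)=\sum_{0<j<J}\ \sum_{k\ge1}c_j(k)h_j(ks)+\sum_{\mathfrak p}r(\varepsilon_N,s\log N)\log N .\tag{4.2}$$

This is clear for $\Re(s)$ large. It persists for $\Re(s)>0$, because $h_j$ decays exponentially to the right and $r(\varepsilon_N,u)=O(N^{-2})$ for $\Re(u)\ge1$.

Choose $\varphi\in(0,\pi/2)$ with two properties. The ray $\ell=e^{i\varphi}\mathbb R_{>0}$ contains no pole of any $h_j$ with $0<j<J$. Also $\varphi$ is not the limit of $\arg u_i(\varepsilon)$ as $\varepsilon\to0^+$ for any $i\in I$. Only countably many angles are excluded. Then take $N_0$ large, and define

$$L_j(y)=\sum_{k\geq1}c_j(k)k^{-y},\qquad S(x)=\sum_{\mathfrak p}\sum_{i\in I}m_i\left(\frac{-u_i(\varepsilon_N)}{\log N}\right)^{x},$$

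with the branch used in (2.1). Both series converge in a right half-plane. Since

$$\Gamma(y)L_j(y)=\int_0^\infty\psi_j(u)u^{y-1}du,\tag{4.3}$$

Lemma 2.4 shows that $L_j$ is meromorphic on $\mathbb C$. So is $\widehat h_j$ for $0<j<J$.

PROPOSITION 4.1. *The function $F$ is holomorphic near $\ell$ and decays exponentially along it. For $\Re(y)$ large and $y\notin\mathbb Z$,*

$$\widehat F(y)=\sum_{0<j<J}L_j(y)\widehat h_j(y)+\frac{\pi}{\sin\pi y}\,S(y-1)+\sum_{\mathfrak p}(\log N)^{1-y}\,r^*(\varepsilon_N,y).\tag{4.4}$$

*Here $\sin(\pi y)\,r^*(\varepsilon,y)$ is entire in $y$ and is $O(\varepsilon^J)$, locally uniformly in $y$. In particular the last sum in* (4.4) *is meromorphic on $\mathbb C$.*

*In case* (B), *for $n\geq0$, the residue of $r^*(\varepsilon,y)$ at $y=-n$ is the coefficient $r_n(\varepsilon)$ of $u^n$ in $r(\varepsilon,u)$.*

*Proof.* We first bound $r(\varepsilon,u)$ for $u\in\ell$ and small $\varepsilon>0$.

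If $|u|\ge\tau$, then $\psi$ is holomorphic in a fixed $\varepsilon$-disc and is $O(e^{-\Re(u)})$ there. So $r=O(\varepsilon^Je^{-\Re(u)})$.

If $|u|\le\tau$, then the holomorphic function (4.1) contributes $O(\varepsilon^J)$ to $r$. For the polar terms use

$$\frac1{u-a}=\sum_{n<J}\frac{a^n}{u^{n+1}}+\frac{a^J}{u^J(u-a)},\qquad a=u_i(\varepsilon)=O(\varepsilon).$$

The choice of $\varphi$ gives $|u-a|\gg|u|$. It follows that $r=O(\varepsilon^J|u|^{-J-1})$ for $|u|\le\tau$.

These bounds, and the choice of $\ell$, show that (4.2) is holomorphic near $\ell$ and can be integrated term by term for $\Re(y)$ large. The exponential decay holds because $F$ is a Dirichlet series with no constant term. The double sum in (4.2) gives $\sum_jL_j\widehat h_j$, and the sum over primes gives

$$\sum_{\mathfrak p}(\log N)^{1-y}\int_\ell r(\varepsilon_N,u)u^{y-1}du .$$

Split the last integral at $b=\tau e^{i\varphi}$. The part beyond $b$ is entire and is $O(\varepsilon^J)$.

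On the segment $[0,b]$, the function (4.1) minus its Taylor polynomial in $\varepsilon$ is a power series in $u$ with coefficients $O(\varepsilon^J(2\tau)^{-n})$. We integrate it by (2.2). The result has the properties claimed for $r^*$, including the statement on residues in case (B).

By (2.1), the polar terms integrate to

$$\frac{\pi}{\sin\pi y}\sum_{i\in I}m_i\bigl(-u_i(\varepsilon)\bigr)^{y-1}+\sum_{i\in I}m_i\sum_{n\ge0}\frac{u_i(\varepsilon)^nb^{\,y-1-n}}{y-1-n}.\tag{4.5}$$

The second sum in (4.5) is holomorphic in a fixed $\varepsilon$-disc. The Taylor polynomial of degree $<J$ that we must subtract from the polar terms is built from the functions $u_i(\varepsilon)^nu^{-n-1}$ with $n<J$. Hence it integrates exactly to the Taylor polynomial of this second sum. The difference is $O(\varepsilon^J)$, with at most simple poles at the integers, and we include it in $r^*$. The first sum in (4.5) produces $S(y-1)$. $\square$

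## 5. Ghost roots on the unit circle

Suppose that $F$ were meromorphic at $0$. By Lemma 2.4, $\widehat F$ would be meromorphic on $\mathbb C$, with the Laurent coefficients of $F$ as residues. In case (B) we show that the residues grow too fast. In case (C) we show that $\widehat F$ has a branch point.

PROPOSITION 5.1. *In case* (B) *the function $F$ is not meromorphic at $0$.*

*Proof.* We first check that some $\psi_j$ with $j\ge1$ has a pole. Let $e^{u_0}$ be a ghost root. Near $u_0$, the function $\psi$ differs by a holomorphic function from

$$\sum_{\omega_i(0)=e^{u_0}}\frac{m_i}{u-\log\omega_i(\varepsilon)},$$

where the logarithms take the value $u_0$ at $\varepsilon=0$. The coefficient of $\varepsilon^j$ in this sum is the principal part of $\psi_j$ at $u_0$. The sum does depend on $\varepsilon$, because the $\omega_i$ in it are distinct and nonconstant. This proves the claim.

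Since $\psi_j$ has period $2\pi i$, the set

$$\mathcal S=\{(\theta,j):\ \theta>0,\ j\ge1,\ \psi_j\text{ has a pole at }i\theta\}$$

is nonempty. The numbers $\theta$ that occur lie in a discrete set bounded away from $0$. So $\theta\delta_j$ attains a minimum $v_0>0$ on $\mathcal S$, and does so at finitely many pairs. Call these pairs *extreme*, and let $(\theta_0,j_0)$ be the extreme pair with the largest $\theta$. Take $J\ge2q$ larger than $j$ for every extreme pair, and so large that

$$\tau(J/q-1)>v_0+1.\tag{5.1}$$

Suppose that $F$ is meromorphic at $0$, with Laurent coefficients $a_n$. They grow at most exponentially, so the function

$$B(w)=\sum_{n\ge0}\frac{a_nw^n}{n!}$$

is entire. We shall find a pole of $B$.

Let $\psi_{j,n}$ and $h_{j,n}$ be the coefficients of $u^n$ in $\psi_j$ and $h_j$. As $\psi_j$ is regular at $0$, (4.3) shows that $L_j$ is entire and that $L_j(-n)=(-1)^nn!\,\psi_{j,n}$. Taking residues in (4.4) gives, for $n\geq0$,

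$$a_n=\sum_{0<j<J}(-1)^nn!\,\psi_{j,n}h_{j,n}+\sum_{\mathfrak p}(\log N)^{n+1}r_n(\varepsilon_N).\tag{5.2}$$

We have $r_n(\varepsilon_N)=O(N^{-J/q}\tau^{-n})$. So the contribution of the last sum to $B(w)$ is dominated by

$$\sum_{\mathfrak p}N^{-J/q+|w|/\tau}\log N .$$

By (5.1) this contribution is holomorphic for $|w|<v_0+1$.

Let $h_j^+$ be $h_j$ with its polar term at $0$, if any, removed. For small $|w|$, the $j$th term of (5.2) contributes

$$\sum_{n\ge0}\psi_{j,n}h_{j,n}(-w)^n=\frac1{2\pi i}\int_{|u|=\tau}\psi_j(u)\,h_j^+(-w/u)\,\frac{du}u .$$

Move the contour out to a large circle that avoids the poles of $\psi_j$. If the radius is large enough, the new integral is holomorphic for $|w|<v_0+1$. Put $w=iv$. Up to a function holomorphic for $|v|<v_0+1$, we obtain

$$B(iv)=-\sum_{\theta,j}R_{\theta,j}(v),\qquad R_{\theta,j}(v)=\operatorname*{Res}_{u=i\theta}\ \frac{\psi_j(u)\,h_j^+(-iv/u)}{u}.\tag{5.3}$$

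The sum is over finitely many poles $i\theta$ of the $\psi_j$, with $\theta$ of either sign, and it includes all the extreme pairs.

Suppose that $\psi_j$ has a pole of order $d$ at $i\theta$. Then $R_{\theta,j}(v)$ is a combination of the derivatives of $h_j^+$ of order less than $d$, evaluated at $-v/\theta$. The coefficients are polynomials in $v$, and that of the highest derivative is a nonzero multiple of $v^{d-1}$. Hence $R_{\theta,j}$ is meromorphic where $\Re(\delta_j-v/\theta)>0$. At a point $v\ne0$ of this region, it has a pole exactly when $H$ has a pole at $\delta_j-v/\theta$.

By the definition of $v_0$, all the terms of (5.3) are meromorphic in a neighbourhood of the interval $[0,v_0)$. So (5.3) remains valid there. Consider the points

$$v_m=v_0-\theta_0/m,$$

with $m$ a large prime.

If $(\theta,j)$ is not extreme, and in particular if $\theta<0$, then the numbers $\delta_j-v_m/\theta$ are distinct and have a positive limit. So they are not poles of $H$ when $m$ is large.

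If $(\theta,j)$ is extreme, then $\delta_j-v_m/\theta=(\theta_0/\theta)/m$, and $\theta_0/\theta\ge1$. By Lemma 2.3 this is a pole of $H$ for $(\theta_0,j_0)$ and for no other extreme pair.

Thus exactly one term of (5.3) has a pole at $v_m$. This contradicts the fact that $B$ is entire. $\square$

PROPOSITION 5.2. *In case* (C) *the function $F$ is not meromorphic at $0$.*

*Proof.* Suppose that it is. By Lemma 2.4 and Proposition 4.1, $S(x)$ then extends meromorphically to $\mathbb C$.

For $i\in I$ we have $-u_i(\varepsilon_N)=c_iN^{-e_i}(1+O(\varepsilon_N))$ with $c_i\neq0$ and $e_i>0$, and the last factor is a convergent power series. Raising to the power $x$ and collecting terms, we get

$$\sum_{i\in I}m_i\bigl(-u_i(\varepsilon_N)\bigr)^x=\sum_{e,\kappa}C_{e,\kappa}(x)\,N^{-ex-\kappa}.\tag{5.4}$$

Here $e$ runs over the distinct values of the $e_i$, $\kappa$ runs over the nonnegative multiples of $1/q$, and the $C_{e,\kappa}$ are entire. The left side is a nontrivial combination of distinct exponentials in $x$, so not all the $C_{e,\kappa}$ vanish. Discard those that do.

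Let $x_0$ be the largest value of $-\kappa/e$ among the remaining pairs. Then $ex_0+\kappa\ge0$ for every pair. Call a pair *extreme* if equality holds, and let $(e_0,\kappa_0)$ be the extreme pair with the smallest $e$.

The terms of (5.4) with $ex_0+\kappa>2$ have sum $O(N^{-2})$, locally uniformly for $\Re(x)\ge x_0$. So, up to a function holomorphic in $\Re(x)>x_0$,

$$S(x)=\sum_{ex_0+\kappa\le2}C_{e,\kappa}(x)\,\Pi(x,ex+\kappa),\tag{5.5}$$

where the sum is finite and

$$\Pi(x,z)=\sum_{\mathfrak p}(\log N)^{-x}N^{-z}=\frac1{\Gamma(x+1)}\int_0^\infty H(z+t)\,t^x\,dt .$$

Interpreted near $t=0$ by (2.2), this integral is holomorphic in $(x,z)$ whenever $x\notin\mathbb Z$, $\Re(z)>0$, and the half-line $z+[0,\infty)$ contains no pole of $H$.

Put $x_m=x_0+1/(me_0)$, with $m$ a large prime. For each pair in (5.5), consider the positive number $z_m=ex_m+\kappa$. If the pair is not extreme, then the $z_m$ are distinct and have a positive limit, so $H$ is regular at $z_m$ for large $m$. If the pair is extreme, then $z_m=(e/e_0)/m$. By Lemma 2.3 we can fix $m$ so that $z_m$ is a pole of $H$ for $(e_0,\kappa_0)$ and for no other pair.

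For any $c>0$, the function $H$ has only finitely many poles with $\Re(z)\geq c$ and $|\Im(z)|\le1$. Hence (5.5) continues along a thin strip just above the real axis, from $+\infty$ to the upper half of a small disc about $x_m$.

We examine each term in this half-disc. Split the integral defining $\Pi$ at a small $t_1>0$, and take the disc small compared with $t_1$. On $[t_1,\infty)$ we may push the path slightly upwards, past the real poles. This part then extends holomorphically to the whole disc.

If $H$ is regular at $z_m$, then the part over $[0,t_1]$ is meromorphic on the disc by (2.2). For $(e_0,\kappa_0)$ we must first remove the polar term $A/(z+t-z_m)$ from $H(z+t)$, where $A\ne0$, and integrate it by (2.1). It follows that $S(x)$ differs from

$$\frac{\pi A\,C_{e_0,\kappa_0}(x)\,e_0^{\,x}}{\Gamma(x+1)\sin\pi(x+1)}\,(x-x_m)^x$$

by a function meromorphic on the disc.

The factor in front is meromorphic and not identically zero. The function $(x-x_m)^x$ is not meromorphic at $x_m$, since a circuit of $x_m$ multiplies it by $e^{2\pi ix}$. This is a contradiction. $\square$

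Lemma 2.2 and Propositions 3.1, 5.1 and 5.2 prove Theorem 1.3, and with it Theorem 1.2.

## 6. Cone integrals and nilpotent groups

We now take $K=\mathbb Q$. Recall from [7] that a *cone integral* $Z_{\mathcal D}(s,p)$ is the integral of $|f_0|^s|g_0|$ over the subset of $\mathbb Z_p^n$ defined by finitely many inequalities $v(f_i)\le v(g_i)$. Here $v$ is the $p$-adic valuation, and the $f_i$ and $g_i$ are fixed nonzero polynomials over $\mathbb Q$. The Euler product $Z_{\mathcal D}(s)$ is formed by dividing each local factor by its constant coefficient $a_{p,0}$, and omitting the finitely many primes with $a_{p,0}=0$.

We use three results of du Sautoy and Grunewald.

(i) For almost all $p$, $Z_{\mathcal D}(s,p)$ is a fixed finite sum of terms

$$c_p\,(p-1)^{a}\,p^{-n}\prod_j\frac{p^{-A_js-B_j}}{1-p^{-A_js-B_j}},$$

where $a,A_j\ge0$ and $B_j\ge1$ are integers, and $c_p$ is the number of $\mathbb F_p$-points of a fixed scheme of finite type over $\mathbb Z$. The remaining local factors are rational in $p^{-s}$ [7, Cor. 3.2 and Prop. 3.3].

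(ii) $a_{p,0}\to1$ as $p\to\infty$ [7, Lemma 4.10].

(iii) If $G$ is finitely generated nilpotent of Hirsch length $d$, then there are cone data $\mathcal D$ such that $\zeta^*_{G,p}(s)=(1-p^{-1})^{-d}Z_{\mathcal D}(s-d,p)$ for almost all $p$. The remaining local factors are rational in $p^{-s}$ [7, Thms. 5.1 and 5.3, Cor. 5.6].

To pass from rational to integer coefficients we need the following standard fact; compare [16].

LEMMA 6.1. *Suppose that an integer linear combination of the numbers of $\mathbb F_p$-points of fixed schemes of finite type over $\mathbb Z$ equals $g(p)$ for almost all $p$, where $g\in\mathbb Q(X)$. Then $g\in\mathbb Z[X]$.*

*Proof.* The function $g$ takes integer values at infinitely many integers, so it is a polynomial. By Grothendieck's trace formula, the given combination is the trace of Frobenius on a virtual $l$-adic representation of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Each power $p^k$ is the trace on a one-dimensional representation, and these representations are distinct. By Chebotarev's theorem the assumed identity is an identity of characters. Irreducible characters are linearly independent, so the coefficients of $g$ are multiplicities in the virtual representation. $\square$

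*Proof of Theorem* 1.4. Let $Q(X,Y)$ be the product of the binomials $1-X^{-B_j}Y^{A_j}$ with $A_j>0$ that occur in (i). For almost all $p$, the function $Q(p,p^{-s})Z_{\mathcal D}(s,p)$ is a polynomial in $p^{-s}$. Each of its coefficients is a fixed combination of the numbers $c_p$, with multipliers that are values at $p$ of elements of $\mathbb A$.

It follows that $QW_0$ is a polynomial in $Y$ over $\mathbb Q(X)$. Clear a monic denominator and apply Lemma 6.1, noting that $p^kc_p$ is again a number of points. This shows that $QW_0\in\mathbb A[Y]$.

By (ii), $W_0(X,0)\to1$ as $X\to\infty$. So $W_0(X,0)$ is a quotient of two monic integer polynomials, and hence a unit of $\mathbb A$. Thus $W_0(X,Y)/W_0(X,0)$ is admissible, and Theorem 1.2 applies. $\square$

*Proof of Theorem* 1.5. By (iii), $\zeta_G^*(s)$ is $Z_{\mathcal D}(s-d)$ times finitely many nonzero rational functions of the variables $p^{-s}$. The hypothesis on $G$ gives the hypothesis of Theorem 1.4 for $\mathcal D$. The shift by $d$ replaces $Y$ by $X^dY$, and so preserves the class of cyclotomic functions. Theorem 1.4 now gives the result. $\square$

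When $\zeta_G^*(s)$ is not of the form described in Theorem 1.5, Theorem 1.3 identifies the largest half-plane of meromorphy. Its abscissa is a rational number that can be read off from the local factor.

We close with two questions that our method leaves open.

(1) Is the whole line $\Re(s)=\beta$ a natural boundary? The transforms of Section 4 depend on the scaling $s\mapsto s\log N$, which fixes $s=0$ and no other point of the line $\Re(s)=0$.

(2) What happens when the local factors are not uniform in $p$? Uniformity is a real restriction: du Sautoy and Lee [9] have shown that it fails for the normal zeta function of the free nilpotent group of class eight on two generators. The first case to consider is that of finitely many rational functions selected by Frobenius classes, where Artin $L$-functions should take the place of $\zeta_K$.
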